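\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[breaklinks]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}
\newcommand{\Ae}{\mathfrak{ae}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Sharp bounds for Lipschitz and H\"older extension from finite subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Naor and Rabani showed that extending a Banach space-valued function from an $n$-point subset of a metric space can force its Lipschitz constant to grow by a factor of order $\sqrt{\log n}$. We prove that this happens already for a subset of $\ell_1^{O(\log n)}$ and a target of dimension at most $\log_2 n$, in which case $\sqrt{\log n}$ is the exact order. It also happens for a target that is a subspace of $\ell_1$. For the targets $\ell_q$ with $1\le q\le 2$ we show that the exact order is $\sqrt{(\log n)/\log\log n}$. This improves the Johnson--Lindenstrauss extension theorem and determines the optimal quality of vertex cut sparsifiers. For fixed $\alpha\in(1/2,1)$, we show that the optimal loss in extending $\alpha$-H\"older functions has order $k^{\alpha-1/2}/\log k$ when the target is $\ell_2^k$, and order $(\log n)^{\alpha-1/2}/(\log\log n)^{\alpha+1/2}$ when the target is $\ell_2$ and the subset has $n$ points. This proves a conjecture of Kalton and answers two questions of Naor and Rabani. The order of growth for unrestricted Banach targets is not determined here.
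\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d)$ be a metric space, $S\subset X$, and $Z$ a Banach space. We write $e(X,S,Z)$ for the infimal $K$ such that each Lipschitz function $f:S\to Z$ has an extension $F:X\to Z$ with $\|F\|_{\Lip}\le K\|f\|_{\Lip}$. The supremum of this quantity over all $S\subset X$ is $e(X,Z)$, and its supremum over the sets $S$ with at most $n$ points is $e_n(X,Z)$. Maximizing $e_n(X,Z)$ over $X$ and $Z$ gives the parameter $\Ae(n)$. The symbols $\lesssim,\gtrsim,\asymp$ hide positive universal constants, a subscript indicates a parameter on which the constant may depend, and logarithms are natural unless a base is shown.

The known bounds on $\Ae(n)$ are
\begin{equation}\label{eq:known}
\sqrt{\log n}\lesssim \Ae(n)\lesssim \frac{\log n}{\log\log n}.
\end{equation}
The upper bound is due to Lee and Naor~\cite{LN05}. The lower bound is the main theorem of Naor and Rabani~\cite{NR17}, and it removed a factor $\sqrt{\log\log n}$ from a bound of Johnson and Lindenstrauss~\cite{JL84}. The domain in~\cite{NR17} is built from an expander, and the target is a Wasserstein space of dimension $n-1$. Our first result shows that both can be taken to be normed spaces of logarithmic dimension.

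\begin{theorem}\label{thm:cube}
For every $k\in\N$ and $p\in[1,\infty)$ there are a set $S\subset \ell_p^{7k}$ with $|S|=2^k$ and a $k$-dimensional normed space $Z$ such that
\begin{equation}\label{eq:cube}
e(\ell_p^{7k},S,Z)\ge \frac14 k^{\frac1{2p}}.
\end{equation}
When $p=1$, the estimate~\eqref{eq:cube} also holds for a $2^k$-dimensional subspace $Z$ of $\ell_1$.
\end{theorem}

The case $p=1$ contains the lower bound in~\eqref{eq:known}, and for targets of this dimension it is optimal. Indeed, one can view $Z$ as a subspace of $\ell_\infty$, extend coordinatewise, and return to $Z$ by a projection of norm at most $\sqrt{\dim Z}$, which exists by the Kadec--Snobar theorem~\cite{KS71}. Hence
\begin{equation}\label{eq:lowdim}
k\le \log_2 n\implies \frac14\sqrt k\le \sup\big\{e_n(X,Z):\ X\text{ a metric space},\ \dim Z\le k\big\}\le \sqrt k .
\end{equation}
For $p=2$, Theorem~\ref{thm:cube} removes the iterated logarithm from the lower bound $\sqrt[4]{(\log n)/\log\log n}$ of Mendel and Naor~\cite{MN13}. It was asked in~\cite[\S1.3]{NR17} whether for each $p\in[1,2]$ some Banach space $Z$ satisfies $e_n(\ell_p,Z)/(\log n)^{1/p-1/2}\to\infty$, and this was noted there for $p>4/3$. Since $1/(2p)>1/p-1/2$ when $p>1$, the $\ell_2$-sum of the targets in Theorem~\ref{thm:cube} gives a positive answer for all $p\in(1,2]$.

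Theorem~\ref{thm:cube} strengthens the theorem of~\cite{NR17}, but it does \emph{not} improve the order of either bound in~\eqref{eq:known}, and we have not been able to do so. What we do determine is the exact order for Hilbert space and for $\ell_1$ as targets, as well as in the H\"older problem that is the subject of the second theorem of~\cite{NR17}.

\subsection{Functions with values in $\ell_q$}
Johnson and Lindenstrauss~\cite{JL84} proved that
$$
\sqrt{\frac{\log n}{\log\log n}}\lesssim e_n(\ell_1,\ell_2)\le e_n(\ell_\infty,\ell_2)\lesssim\sqrt{\log n};
$$
see~\cite{Men18} for another proof of the upper bound. For the target $\ell_1$, the lower bounds $e_n(\ell_\infty,\ell_1)\gtrsim\sqrt{(\log n)/\log\log n}$ and $e_n(\ell_1,\ell_1)\gtrsim \sqrt{\log n}/\log\log n$ appear in work of Makarychev and Makarychev~\cite{MM16}, the second one relying on~\cite{FJS88}. Naor~\cite{Nao26} recently obtained $e_n(\ell_1,\ell_1)\lesssim\sqrt{\log n}$ from his solution of Ball's extension problem. One might expect the lower bound $\sqrt{\log n}$ to persist for these targets. It does not.

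\begin{theorem}\label{thm:lq}
For every $q\in[1,2]$ and $n\ge 16$,
$$
e_n(\ell_1,\ell_q)\asymp e_n(\ell_\infty,\ell_q)\asymp\sqrt{\frac{\log n}{\log\log n}}.
$$
The upper bound holds for $e_n(X,\ell_q)$ for every metric space $X$.
\end{theorem}

The new assertions here are the upper bound and the lower bound on $e_n(\ell_1,\ell_1)$. Together with Theorem~\ref{thm:cube}, they show that extension from $n$ points into subspaces of $\ell_1$ is asymptotically harder than extension into $\ell_1$ itself.

\subsection{H\"older functions with values in Hilbert space}
For $\alpha\in(0,1]$, let $\|f\|_{\Lip(\alpha)}$ be the $\alpha$-H\"older constant of $f$, and define $e^\alpha$ and $e_n^\alpha$ by replacing the metric $d$ with $d^\alpha$ in the definitions above. For $\alpha\le 1/2$, Hilbert space-valued functions extend with no loss, by Minty's theorem~\cite{Min70}. For $\alpha\in(1/2,1]$, Kalton~\cite[Problem~11.3]{Kal04} conjectured that $e^\alpha(\ell_\infty,\ell_2^k)\lesssim k^{\alpha-1/2}$. Naor and Rabani~\cite[Theorem~4]{NR17} proved
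\begin{equation}\label{eq:NRholder}
e^\alpha(\ell_\infty,\ell_2^k)\gtrsim k^{\frac{2\alpha-1}{4\alpha}}+k^{\alpha^2-\frac12}
\quad\text{and}\quad
e^\alpha_n(\ell_\infty,\ell_2)\gtrsim (\log n)^{\frac{2\alpha-1}{4\alpha}}+\Big(\frac{\log n}{\log\log n}\Big)^{\alpha^2-\frac12}.
\end{equation}
They asked~\cite[Questions~2 and~3]{NR17} whether these two quantities are at least constant multiples of $k^{\alpha-1/2}$ and $(\log n)^{\alpha-1/2}$, respectively.

\begin{theorem}\label{thm:holder}
For every $\alpha\in(1/2,1]$ and every integer $k\ge2$,
\begin{equation}\label{eq:holder}
\frac{k^{\alpha-\frac12}}{1+(1-\alpha)\log k}\lesssim e^\alpha(\ell_1,\ell_2^k)\le e^\alpha(\ell_\infty,\ell_2^k)\lesssim \frac{k^{\alpha-\frac12}}{1+(2\alpha-1)^2(1-\alpha)\log k}.
\end{equation}
For $n\ge16$, the same two bounds hold for $e_n^\alpha(\ell_1,\ell_2)$ and $e_n^\alpha(\ell_\infty,\ell_2)$ with $k=(\log n)/\log\log n$. The upper bounds hold with any metric space in place of $\ell_\infty$.
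\end{theorem}

In particular, for every fixed $\alpha\in(1/2,1)$,
$$
e^\alpha(\ell_\infty,\ell_2^k)\asymp_\alpha \frac{k^{\alpha-\frac12}}{\log k}
\qquad\text{and}\qquad
e_n^\alpha(\ell_\infty,\ell_2)\asymp_\alpha\frac{(\log n)^{\alpha-\frac12}}{(\log\log n)^{\alpha+\frac12}}.
$$
So Kalton's conjecture holds with a universal constant, and the exponents in~\eqref{eq:NRholder} improve to the optimal value $\alpha-1/2$. Both questions of~\cite{NR17} nevertheless have negative answers, because of the logarithmic factors.

The upper bounds in Theorems~\ref{thm:lq} and~\ref{thm:holder} come from one construction. At each scale we take the barycenter of a probability measure that maximizes its variance plus a multiple of its entropy, minus a distance penalty. The variance term, familiar from the proofs of the Kirszbraun and Minty theorems, gives a $\frac12$-H\"older estimate. The entropy term gives a Lipschitz estimate for the same function. We then average over many scales. Saving an iterated logarithm by telescoping volume ratios across scales is an idea from~\cite{FHRT03,LN05}. When $\alpha<1$ the average saves a further logarithm, since different scales are at their worst on different pairs of points.

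For the lower bounds we use an almost Euclidean subspace of $\ell_1$, as in~\cite{JL84} and~\cite[\S4.2]{NR17}. The new feature is that a point of the domain records a vector at many resolutions simultaneously, with each resolution weighted according to $\alpha$.

\subsection{What remains open}
Our results leave~\eqref{eq:known} as it was. They show that an example in which the loss grows faster than $\sqrt{\log n}$ cannot have $\ell_q$ as its target for any $q\in[1,2]$. We do not know whether $\sqrt{\log n}$ is the correct order even for subspaces of $\ell_1$. The two sides of~\eqref{eq:holder} agree up to a factor of $(2\alpha-1)^{-2}$, and we have not determined the dependence on $\alpha$ as $\alpha\to1/2$. We also do not address the finite dimensional form of Ball's extension theorem proposed in~\cite[\S1.2]{NR17}, beyond the special case that is Kalton's conjecture.

\section{Vertex sparsifiers and $0$-Extension}

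This section is not used in the proofs. Let $(V,w)$ be a finite graph with nonnegative edge weights and let $T\subset V$. A \emph{cut sparsifier of quality $Q$}, a notion due to Moitra~\cite{Moi09}, is a nonnegatively weighted graph on the vertex set $T$ with the following property. For each $A\subset T$, the weight of its cut $(A,T\smallsetminus A)$ is between $1$ and $Q$ times the least weight of a cut of $(V,w)$ that separates $A$ from $T\smallsetminus A$. Let $Q_n^{\mathrm{cut}}$ be the best quality that can always be achieved when $|T|\le n$. Makarychev and Makarychev~\cite{MM16} proved that $Q_n^{\mathrm{cut}}=e_n(\ell_1,\ell_1)$. Theorem~\ref{thm:lq} therefore improves both the lower bound of~\cite{MM16} and the upper bound of~\cite{Nao26}.

\begin{corollary}
$Q_n^{\mathrm{cut}}\asymp\sqrt{(\log n)/\log\log n}$ for every $n\ge16$.
\end{corollary}

The example of~\cite{NR17} was motivated by the $0$-Extension problem. For that problem with $n$ terminals, Schwartz and Tur~\cite{ST21} have since found an integrality gap of order $(\log n)^{2/3}$, and Chen and Zhu~\cite{CZ26} one of order $(\log n)^{1-\e}$ for every fixed $\e>0$. These results bound the cost of integral assignments from below. They do not give lower bounds on $\Ae(n)$, for which one must also rule out fractional assignments, since an extension may take values that are averages of the given ones.

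\section{Proof of Theorem~\ref{thm:cube}}

We use two copies of the discrete cube, as in~\cite{JLS86} and~\cite[\S4.1]{NR17}. An error correcting code plays the role of the magnification in~\cite[\S3.1]{NR17}. The coordinatewise averaging below appears, for a Euclidean target, in~\cite[Lemma~6.3]{CMMV26}.

Put $\Omega=\{-1,1\}^k$, $N=6k$ and $r=2k^{1/(2p)}$. By Hoeffding's inequality, a Hamming ball of radius $N/4$ contains at most a fraction $e^{-N/8}\le 2^{-k}$ of $\{-1,1\}^N$. A greedy choice therefore gives $c:\Omega\to\{-1,1\}^N$ such that $c(x)$ and $c(y)$ differ in at least $N/4$ coordinates whenever $x\ne y$. Define
$$
s_x\eqdef\big(x,\,rN^{-1/p}c(x)\big)\in\ell_p^{7k}\qquad\text{and}\qquad S\eqdef\{s_x:\ x\in\Omega\}.
$$
Then $\|s_x-(x,0)\|_p=r$. For $x\neq y$, the second blocks of $s_x$ and $s_y$ are at distance at least $2r\cdot4^{-1/p}\ge r/2$.

For the first assertion, let $Z$ be $\R^k$ with the norm $\max\{\|z\|_p,\frac r4\|z\|_\infty\}$, let $f(s_x)=x$, and let $T$ be the identity on $\R^k$. For the second assertion, where $p=1$, let $Z=\R^\Omega$ and define
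$$
Tz\eqdef\sum_{x\in\Omega}z_xx\in\R^k,\qquad \|z\|_Z\eqdef\|Tz\|_1+\frac r4\sum_{x\in\Omega}|z_x|.
$$
This space is isometric to a subspace of $\ell_1$. Let $f(s_x)$ be the coordinate vector indexed by $x$. In both cases $f:S\to Z$ is $1$-Lipschitz, $Tf(s_x)=x$, and
\begin{equation}\label{eq:T}
\forall\, z\in Z,\qquad \max\Big\{\|Tz\|_p,\frac r4\|Tz\|_\infty\Big\}\le\|z\|_Z .
\end{equation}

Let $F:\ell_p^{7k}\to Z$ be a $K$-Lipschitz extension of $f$, and put $\Phi(x)=TF(x,0)$ for $x\in\Omega$. Write $x^{(i)}$ for $x$ with its $i$th sign reversed. By~\eqref{eq:T},
$$
\|\Phi(x)-x\|_p\le Kr\qquad\text{and}\qquad |\Phi_i(x)-\Phi_i(x^{(i)})|\le\frac{8K}r .
$$
For $x$ uniform on $\Omega$ we get $\E[x_i\Phi_i(x)]=\frac12\E[x_i(\Phi_i(x)-\Phi_i(x^{(i)}))]\le 4K/r$. Hence, by H\"older's inequality,
$$
k=\E\langle x,\Phi(x)\rangle+\E\langle x,x-\Phi(x)\rangle\le\frac{4Kk}{r}+k^{1-\frac1p}Kr=4Kk^{1-\frac1{2p}},
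$$
which is~\eqref{eq:cube}.\qed

\section{Proof of the upper bounds in Theorems~\ref{thm:lq} and~\ref{thm:holder}}

Throughout this section $(X,d)$ is a metric space, $S\subset X$ is finite and nonempty unless stated otherwise, and $\delta(x)=d(x,S)$.

\subsection{A regularized barycenter}\label{sec:bary}
Fix $\alpha\in(0,1]$, a real number $m\ge1$, a Hilbert space $H$, and $f:S\to H$ with $\|f\|_{\Lip(\alpha)}\le1$. For $R>0$, an \emph{$R$-partition} is a partition $\cP$ of $S$ together with vectors $\{v_P\}_{P\in\cP}\subset H$ such that $\|f(a)-v_P\|\le R^\alpha$ whenever $a\in P\in\cP$. Given an $R$-partition, define for $s>0$ and $x\in X$,
$$
W_s(x)\eqdef\sum_{P\in\cP}\exp\Big(-sm\frac{d(x,P)^2}{R^2}\Big).
$$
We say that $x$ is \emph{good at scale $R$} if
\begin{equation}\label{eq:good}
\delta(x)\le R\qquad\text{and}\qquad W_{1/4}(x)\le e^{102m}W_{16}(x).
\end{equation}

\begin{lemma}\label{lem:bary}
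Fix an $R$-partition, and let $U$ be the set of points whose distance to some good point is less than $R$. There is $B:U\to H$ such that for all $x,y\in U$ and $a\in S$,
\begin{align}
d(x,a)\le 3R&\implies\|B(x)-f(a)\|\lesssim R^\alpha,\label{eq:Bclose}\\
t\eqdef d(x,y)/R\le 1&\implies \|B(x)-B(y)\|\lesssim R^\alpha\min\big\{\sqrt t,\sqrt m\,t\big\}.\label{eq:Bmod}
\end{align}
\end{lemma}

\begin{proof}
After dividing $d$ by $R$ and the vectors by $R^\alpha$, we may assume that $R=1$. Write $d_P(x)=d(x,P)$. Since $u^\alpha\le u+1$ for $u\ge0$, all $P,Q\in\cP$, $a\in S$ and $x\in X$ satisfy
\begin{equation}\label{eq:coarse}
\|v_P-v_Q\|\le d_P(x)+d_Q(x)+3\qquad\text{and}\qquad\|v_P-f(a)\|\le d_P(x)+d(x,a)+2 .
\end{equation}
For a probability vector $\mu=(\mu_P)_{P\in\cP}$ put
\begin{align*}
\bar\mu&=\sum_P\mu_Pv_P, & V(\mu)&=\sum_P\mu_P\|v_P\|^2-\|\bar\mu\|^2,\\
D_x(\mu)&=\sum_P\mu_Pd_P(x)^2, & \Ent(\mu)&=-\sum_P\mu_P\log\mu_P .
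\end{align*}
The function
$$
\Psi_x(\mu)\eqdef V(\mu)-5D_x(\mu)+\frac1m\Ent(\mu)
$$
is continuous and strictly concave, so it has a unique maximizer $\mu^x$. All coordinates of $\mu^x$ are positive, because $-u\log u$ has infinite slope at $0$. Let $B(x)$ be the barycenter $\sum_P\mu^x_Pv_P$.

We first bound $D_x(\mu^x)$. Since $V(\mu)=\frac12\sum_{P,Q}\mu_P\mu_Q\|v_P-v_Q\|^2$, it follows from~\eqref{eq:coarse} that $0\le V(\mu)\le 3D_x(\mu)+14$. By the Gibbs variational principle, the maximum over $\mu$ of $\frac1m\Ent(\mu)-sD_x(\mu)$ equals $\frac1m\log W_s(x)$. Applying this with $s=5$ and $s=1$ gives
$$
\frac1m\log W_5(x)\le\Psi_x(\mu^x)\le 14-D_x(\mu^x)+\frac1m\log W_1(x).
$$
Let $x\in U$ and let $x_0$ be a good point with $d(x,x_0)<1$. Then $\frac12d_P(x_0)^2-1\le d_P(x)^2\le 2d_P(x_0)^2+2$, so $W_1(x)\le e^mW_{1/4}(x_0)$ and $W_5(x)\ge e^{-10m}W_{16}(x_0)$. With~\eqref{eq:good} we obtain
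\begin{equation}\label{eq:moment}
\forall\, x\in U,\qquad D_x(\mu^x)\le 127 .
\end{equation}
Averaging the second inequality in~\eqref{eq:coarse} against $\mu^x$ now proves~\eqref{eq:Bclose}.

Next, let $x,y\in U$ with $t=d(x,y)\le1$, and write $\mu=\mu^x$, $\nu=\mu^y$. As $\mu$ is an interior maximizer, the quantity
$$
\|v_P\|^2-2\langle\bar\mu,v_P\rangle-5d_P(x)^2-\frac1m\log\mu_P
$$
does not depend on $P$. The same is true for $\nu$ and $y$. Subtract the two expressions, multiply by $\mu_P-\nu_P$, and sum over $P$. The result is
\begin{equation}\label{eq:EL}
2\|\bar\mu-\bar\nu\|^2+\frac1m\sum_P(\mu_P-\nu_P)\log\frac{\mu_P}{\nu_P}=5\sum_P(\mu_P-\nu_P)\big(d_P(y)^2-d_P(x)^2\big).
\end{equation}
Define $\Delta\ge0$ by $\Delta^2=\sum_P(\mu_P-\nu_P)^2/(\mu_P+\nu_P)$, and note that $\Delta^2\le2$. The logarithmic mean is at most the arithmetic mean, so the sum on the left of~\eqref{eq:EL} is at least $2\Delta^2$. On the right we have $|d_P(y)^2-d_P(x)^2|\le t\,(2\min\{d_P(x),d_P(y)\}+1)$. By Cauchy--Schwarz and~\eqref{eq:moment}, the right hand side of~\eqref{eq:EL} is therefore at most
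$$
5t\Delta\Big(\sum_P\mu_P(2d_P(x)+1)^2+\sum_P\nu_P(2d_P(y)+1)^2\Big)^{\frac12}\lesssim t\Delta .
$$
Thus $\|B(x)-B(y)\|^2+\Delta^2/m\lesssim t\Delta$. This gives $\Delta\lesssim\min\{1,mt\}$, and then $\|B(x)-B(y)\|^2\lesssim\min\{t,mt^2\}$, which is~\eqref{eq:Bmod}.
\end{proof}

\subsection{Good scales}
We keep the notation of Section~\ref{sec:bary}.

\begin{lemma}\label{lem:good}
\textup{(i)} If $\dim H\le m$, then for every $R>0$ there is an $R$-partition for which every $x$ with $\delta(x)\le R$ is good.

\textup{(ii)} Let $J\in\N$ satisfy $\log|S|\le mJ$, and at every scale use the partition into singletons, with $v_{\{a\}}=f(a)$. If $i\in\Z$ and $\delta(x)\le2^i$, then $x$ is good at scale $2^j$ for at least $J/2$ values of $j\in\{i,\ldots,i+J-1\}$.
\end{lemma}

\begin{proof}
(i) Assume that $R=1$. Let the vectors $v_P$ form a maximal $1$-separated subset of $f(S)$, and partition $S$ by assigning each $a$ to a vector $v_P$ nearest to $f(a)$. If $\delta(x)\le1$, some $Q\in\cP$ has $d(x,Q)\le1$, so $W_{16}(x)\ge e^{-16m}$. If $d(x,P)\le l$, then $\|v_P-v_Q\|\le l+4$ by~\eqref{eq:coarse}. Comparing volumes, there are at most $(2l+9)^m$ such $P$. Since $m\ge1$,
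$$
W_{1/4}(x)\le\sum_{l=1}^\infty(2l+9)^me^{-m(l-1)^2/4}\le\Big(\sum_{l=1}^\infty(2l+9)e^{-(l-1)^2/4}\Big)^m\le e^{4m},
$$
and~\eqref{eq:good} follows.

(ii) Put $w_j=\log\sum_{a\in S}\exp(-m4^{-j}d(x,a)^2)$. This sequence is nondecreasing, it is bounded above by $mJ$, and $w_{i-2}\ge-16m$. Hence
$$
\sum_{j=i}^{i+J-1}(w_{j+1}-w_{j-2})\le3(mJ+16m)\le51mJ .
$$
The summands are nonnegative, so at least half of them are at most $102m$. At scale $2^j$ we have $\log W_{1/4}(x)=w_{j+1}$ and $\log W_{16}(x)=w_{j-2}$, so each such $j$ satisfies~\eqref{eq:good}.
\end{proof}

\subsection{Averaging over scales}
The next lemma is a Whitney-type gluing with $J$ overlapping scales.

\begin{lemma}\label{lem:glue}
Let $Z$ be a normed space, $\alpha\in(0,1]$, $J\in\N$ and $\omega:(0,1]\to[0,\infty)$, and let $f:S\to Z$ satisfy $\|f\|_{\Lip(\alpha)}\le1$. For each $j\in\Z$, let $G_j\subset\{x:\delta(x)\le2^j\}$, let $U_j=\{x: d(x,G_j)<2^j\}$, and let $F_j:U_j\to Z$. Assume the following.
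\begin{enumerate}
\item[(a)] $\|F_j(x)-f(a)\|\lesssim2^{j\alpha}$ if $x\in U_j$, $a\in S$ and $d(x,a)\le3\cdot2^j$.
\item[(b)] $\|F_j(x)-F_j(y)\|\lesssim2^{j\alpha}\omega(2^{-j}d(x,y))$ if $x,y\in U_j$ and $0<d(x,y)\le2^j$.
\item[(c)] If $i\in\Z$ and $\delta(x)\le2^i$, then $x\in G_j$ for at least $J/2$ values of $j\in\{i,\ldots,i+J-1\}$.
\end{enumerate}
Then $f$ has an extension $F:X\to Z$ with
\begin{equation}\label{eq:glue}
\|F\|_{\Lip(\alpha)}\lesssim4^J+\frac1J\sup_{0<t\le1}\ \sum_{l=0}^{J+1}\frac{\omega(2^{-l}t)}{(2^{-l}t)^\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
Write $u^+=\max\{u,0\}$ and, with the convention $d(x,\emptyset)=\infty$, define
$$
\chi_j(x)\eqdef\big(1-2^{-j}d(x,G_j)\big)^+\cdot\min\Big\{1,\big(2^{J+1-j}\delta(x)-1\big)^+\Big\}.
$$
The function $\chi_j$ takes values in $[0,1]$ and is $2^{J+2-j}$-Lipschitz. Call $j$ \emph{active} at $x$ if $\chi_j(x)>0$. In that case
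\begin{equation}\label{eq:active}
x\in U_j\qquad\text{and}\qquad \tfrac12\delta(x)<2^j<2^{J+1}\delta(x),
\end{equation}
so the active indices lie among $J+2$ consecutive integers.

Let $x\notin S$ and choose $i$ with $2^{i-1}<\delta(x)\le2^i$. The second factor of $\chi_j(x)$ equals $1$ for $j\le i+J-1$, so (c) gives $\sum_j\chi_j(x)\ge J/2$. Put $\lambda_j(x)=\chi_j(x)/\sum_l\chi_l(x)$, which is at most $2/J$, and define
$$
F(x)\eqdef\sum_j\lambda_j(x)F_j(x).
$$
Here and below, terms with coefficient zero are omitted. On $S$ set $F=f$.

Let $a_x\in S$ be a point nearest to $x$. By (a) and~\eqref{eq:active},
\begin{equation}\label{eq:near}
j\text{ active at }x\implies\|F_j(x)-f(a_x)\|\lesssim2^J\delta(x)^\alpha .
\end{equation}
Hence $\|F(x)-f(a_x)\|\lesssim2^J\delta(x)^\alpha$ for all $x\in X$.

Fix distinct $x,y\in X$ with $\delta(x)\ge\delta(y)$, and write $\rho=d(x,y)$. If $\rho\ge\delta(x)/4$, then $d(a_x,a_y)\le9\rho$, and the preceding estimate gives $\|F(x)-F(y)\|\lesssim2^J\rho^\alpha$.

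Suppose that $\rho<\delta(x)/4$. Then $\delta(y)>\frac34\delta(x)$, so every $j$ that is active at $x$ or at $y$ satisfies $2^j>\frac38\delta(x)>\rho$. Consequently
\begin{equation}\label{eq:weights}
\sum_j|\lambda_j(x)-\lambda_j(y)|\le\frac4J\sum_j|\chi_j(x)-\chi_j(y)|\lesssim\frac{2^J\rho}{\delta(x)} .
\end{equation}
Because both families of weights sum to $1$,
\begin{multline*}
F(x)-F(y)=\sum_j\min\{\lambda_j(x),\lambda_j(y)\}\big(F_j(x)-F_j(y)\big)\\
+\sum_j\big(\lambda_j(x)-\lambda_j(y)\big)^+\big(F_j(x)-f(a_x)\big)-\sum_j\big(\lambda_j(y)-\lambda_j(x)\big)^+\big(F_j(y)-f(a_x)\big).
\end{multline*}
By~\eqref{eq:near}, \eqref{eq:weights} and $d(a_x,a_y)\le3\delta(x)$, the last two sums have norm $\lesssim4^J\delta(x)^{\alpha-1}\rho\le4^J\rho^\alpha$. By (b), the $j$th term of the first sum has norm $\lesssim J^{-1}\rho^\alpha\,\omega(2^{-j}\rho)/(2^{-j}\rho)^\alpha$. The indices that occur there lie among $J+2$ consecutive integers and satisfy $2^{-j}\rho\le1$. This proves~\eqref{eq:glue}.
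\end{proof}

\subsection{The upper bounds in Theorem~\ref{thm:holder}}\label{sec:hilbert}
Fix $\alpha\in(1/2,1]$ and write $\e=2\alpha-1$. Let $f:S\to H$ satisfy $\|f\|_{\Lip(\alpha)}\le1$, and let $m\ge1$ and $J\in\N$ be such that $\dim H\le m$ or $\log|S|\le mJ$. Use the partitions of Lemma~\ref{lem:good}, let $G_j$ be the set of points that are good at scale $2^j$, and let $F_j$ be the function given by Lemma~\ref{lem:bary}. The hypotheses of Lemma~\ref{lem:glue} hold with $\omega(t)=\min\{\sqrt t,\sqrt m\,t\}$, for which
$$
\frac{\omega(t)}{t^\alpha}=m^{\e/2}\min\big\{(mt)^{-\e/2},(mt)^{1-\alpha}\big\}.
$$
The minimum is at most $1$. If $\alpha<1$, then its sum along any geometric progression of ratio $2$ is $\lesssim\frac1\e+\frac1{1-\alpha}\lesssim\frac1{\e(1-\alpha)}$. So $f$ has an extension with
\begin{equation}\label{eq:mJ}
\|F\|_{\Lip(\alpha)}\lesssim4^J+\frac{m^{\e/2}}{1+\e(1-\alpha)J}.
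\end{equation}

If $H=\ell_2^k$, take $m=k$. If instead $|S|\le n$, put $k=(\log n)/\log\log n$ and take $m=16k/\e$. In both cases $m^{\e/2}\lesssim k^{\e/2}$, and we choose
$$
J=1+\Big\lfloor\frac\e8\log k\Big\rfloor .
$$
In the second case $k\ge\sqrt{\log n}$, so $J\ge\frac\e{16}\log\log n$ and $mJ\ge\log n$, as required. Finally,
$$
4^J\le4k^{\e/4}\lesssim\frac{k^{\e/2}}{1+\e\log k},
$$
so~\eqref{eq:mJ} gives the right hand side of~\eqref{eq:holder}.

It remains to allow infinite $S$ when $H=\ell_2^k$. Extend the restriction of $f$ to each finite subset of $S$ that contains a fixed point $a_0$. These extensions have uniformly bounded H\"older constants and agree at $a_0$, so their values at any given point lie in a compact set. By Tychonoff's theorem they have a pointwise convergent subnet, and its limit extends $f$ with the same bound.\qed

\subsection{The upper bound in Theorem~\ref{thm:lq}}
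We pass from Hilbert space to $\ell_q$ through the de-H\"oldering factorization of Naor~\cite{Nao26}, applying it separately at each scale. The following lemma is the form of his result that we need. We include the proof, which is his, for completeness.

\begin{lemma}\label{lem:deholder}
Let $q\in[1,2]$, $\theta=2/q$ and $f:S\to\ell_q$. There are a Hilbert space $H$ and functions $g:S\to H$ and $\tau:H\to\ell_q$ such that $\tau\circ g=f$, $\|g(a)-g(b)\|=\|f(a)-f(b)\|_q^{q/2}$ for $a,b\in S$, and
\begin{equation}\label{eq:tau}
\forall\, z,w\in H,\ \forall\, a\in S,\qquad \|\tau(z)-\tau(w)\|_q\le32\big(\|z-g(a)\|+\|w-g(a)\|\big)^{\theta-1}\|z-w\| .
\end{equation}
\end{lemma}

\begin{proof}
By Schoenberg's theorem~\cite{Sch37} there is $\gamma:\R\to\ell_2$ with $\gamma(0)=0$ and $\|\gamma(s)-\gamma(t)\|=|s-t|^{q/2}$. Let $H$ be the $\ell_2$-sum of countably many copies of $\ell_2$, and define coordinatewise
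$$
g_i(a)\eqdef\gamma(f_i(a)),\qquad \tau_i(z)\eqdef\min_{b\in S}\big(f_i(b)+4\|z_i-g_i(b)\|^\theta\big).
$$
Since $\|g_i(a)-g_i(b)\|^\theta=|f_i(a)-f_i(b)|$, we have $\tau\circ g=f$, and $g$ has the stated distances.

Fix $z,w,a,i$, put $u_i=\|z_i-g_i(a)\|+\|w_i-g_i(a)\|$, and let $b$ attain the minimum that defines $\tau_i(z)$. As $1\le\theta\le2$,
$$
4\|z_i-g_i(b)\|^\theta-4\|z_i-g_i(a)\|^\theta\le f_i(a)-f_i(b)\le2\|z_i-g_i(a)\|^\theta+2\|z_i-g_i(b)\|^\theta .
$$
Therefore $\|z_i-g_i(b)\|\le3u_i$ and $\|w_i-g_i(b)\|\le4u_i$. By the mean value theorem,
$$
\tau_i(w)-\tau_i(z)\le4\big(\|w_i-g_i(b)\|^\theta-\|z_i-g_i(b)\|^\theta\big)\le32u_i^{\theta-1}\|z_i-w_i\| .
$$
By symmetry the same bound holds for $|\tau_i(w)-\tau_i(z)|$. Raise it to the power $q$ and sum over $i$. H\"older's inequality gives $\sum_iu_i^{2-q}\|z_i-w_i\|^q\le\|u\|_2^{2-q}\|z-w\|^q$, and~\eqref{eq:tau} follows. Taking $w=g(a)$ shows that $\tau$ does take values in $\ell_q$.
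\end{proof}

Let $|S|\le n$ and let $f:S\to\ell_q$ be $1$-Lipschitz. Put $k=(\log n)/\log\log n$, $m=16k$ and $J=1+\lfloor\frac18\log k\rfloor$. As in Section~\ref{sec:hilbert}, we have $\log|S|\le mJ$ and $4^J\lesssim\sqrt k$.

The function $g$ of Lemma~\ref{lem:deholder} satisfies $\|g\|_{\Lip(1/\theta)}\le1$. Apply Lemma~\ref{lem:good}(ii) and Lemma~\ref{lem:bary} to $g$ at each scale $2^j$. This yields sets $G_j$ that satisfy hypothesis (c) of Lemma~\ref{lem:glue}, and functions $B_j:U_j\to H$. Set $F_j=\tau\circ B_j$.

If $x\in U_j$ and $d(x,a)\le3\cdot2^j$, then~\eqref{eq:tau} with $w=g(a)$ and~\eqref{eq:Bclose} give
$$
\|F_j(x)-f(a)\|_q\lesssim\|B_j(x)-g(a)\|^\theta\lesssim2^j .
$$
If $x,y\in U_j$ and $d(x,y)\le2^j$, then a point $a\in S$ nearest to $x$ is within $3\cdot2^j$ of both $x$ and $y$. So~\eqref{eq:tau}, \eqref{eq:Bclose} and~\eqref{eq:Bmod} give
$$
\|F_j(x)-F_j(y)\|_q\lesssim2^{j(\theta-1)/\theta}\cdot2^{j/\theta}\sqrt m\,\frac{d(x,y)}{2^j}=\sqrt m\,d(x,y).
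$$
Thus Lemma~\ref{lem:glue} applies to $f$ with $\alpha=1$ and $\omega(t)=\sqrt m\,t$. It produces an extension with $\|F\|_{\Lip}\lesssim4^J+\sqrt m\lesssim\sqrt k$.\qed

\section{Proof of the lower bounds in Theorems~\ref{thm:lq} and~\ref{thm:holder}}

All the remaining assertions follow from one example.

\begin{proposition}\label{prop:lower}
For every $\alpha\in(1/2,1]$, every $q\in[1,2]$ and every integer $k$ larger than a universal constant, there is $S\subset\ell_1$ with $\log|S|\lesssim k\log k$ and
$$
e^\alpha(\ell_1,S,\ell_q^k)\gtrsim\frac{k^{\alpha-\frac12}}{1+(1-\alpha)\log k}.
$$
\end{proposition}

Indeed, the lower bounds in Theorems~\ref{thm:lq} and~\ref{thm:holder} are trivial for bounded $k$ and $n$. The case $q=2$ of the proposition is the lower bound in~\eqref{eq:holder}. For the statements about $n$ points, take $k=\lfloor c(\log n)/\log\log n\rfloor$, with a universal constant $c>0$ small enough that $|S|\le n$, and recall that $\ell_q^k$ is $1$-complemented in $\ell_q$. Each lower bound passes from the domain $\ell_1$ to the domain $\ell_\infty$, which contains $\ell_1$ isometrically.

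\subsection{Sign vectors}
We need the following standard form of the almost Euclidean section theorem for $\ell_1$; see~\cite{Kas77,Sch81}. Using sign vectors is what allows us to treat the target $\ell_1$.

\begin{lemma}\label{lem:signs}
For every $k\in\N$ there are $N\lesssim k$ and $u_1,\ldots,u_N\in\{-1,1\}^k$ such that
\begin{equation}\label{eq:signs}
\forall\, v\in\R^k,\qquad\frac1N\sum_{i=1}^N|\langle u_i,v\rangle|\ge\frac13\|v\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Choose the $u_i$ independently and uniformly. For a fixed unit vector $v$, the variables $|\langle u_i,v\rangle|$ are subgaussian with a universal constant, and their mean lies in $[1/\sqrt3,1]$ by Khintchine's inequality. Their average therefore lies in $[\frac12,\frac{11}{10}]$ with probability at least $1-2e^{-cN}$, where $c>0$ is universal. If $N$ is a large enough multiple of $k$, then with positive probability this holds at every point of a $\frac1{10}$-net of the sphere of size at most $21^k$. The left hand side of~\eqref{eq:signs} is a seminorm. On the sphere it is then at most $\frac{11}9$, and hence at least $\frac12-\frac{11}{90}>\frac13$.
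\end{proof}

\subsection{A tower of lattices}
Fix $u_1,\ldots,u_N$ as in Lemma~\ref{lem:signs}, and let $B_2^k$ be the closed Euclidean unit ball of $\R^k$. Define
$$
h\eqdef1+\lfloor(1-\alpha)\log k\rfloor,\qquad b\eqdef k^{2/h},\qquad s_j\eqdef k^{-2}b^j\quad(0\le j\le h).
$$
Thus $s_0=k^{-2}$, $s_h=1$ and $b^{1-\alpha}\le e^2$. Consider integer arrays $z=(z_{ji})$, indexed by $0\le j<h$ and $1\le i\le N$, with the metric
$$
d(z,z')\eqdef\sum_{j=0}^{h-1}\frac{s_j^{1/\alpha}}N\sum_{i=1}^N|z_{ji}-z'_{ji}| .
$$
This metric space is isometric to a subset of $\ell_1$. Say that $z$ \emph{represents} a vector $v\in B_2^k$ if
$$
\forall\, j,i,\qquad\Big|z_{ji}-\frac{\langle u_i,v\rangle}{s_j}\Big|\le1 ,
$$
and let $X$ be the set of arrays that represent at least one vector.

If $z\in X$, then $|z_{0i}|\le k^{5/2}+1$ and $|z_{ji}-z_{0i}s_0/s_j|\le2$. So, once the row $j=0$ is known, every other entry has at most five possible values. Hence
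\begin{equation}\label{eq:count}
\log|X|\le N\big(\log(2k^{5/2}+3)+h\log5\big)\lesssim k\log k .
\end{equation}

\begin{lemma}\label{lem:tower}
If $z$ represents $v$ and $z'$ represents $v'$, then $\|v-v'\|_2\lesssim s_0+d(z,z')^\alpha$.
\end{lemma}

\begin{proof}
Write $\Delta=\|v-v'\|_2$. We may assume that $\Delta\ge12s_0$. Since $\Delta\le2<12s_h$, there is $j\in\{0,\ldots,h-1\}$ with $12s_j\le\Delta<12bs_j$. By~\eqref{eq:signs},
$$
\frac1N\sum_{i=1}^N|z_{ji}-z'_{ji}|\ge\frac\Delta{3s_j}-2\ge\frac\Delta{6s_j}.
$$
Therefore $d(z,z')^\alpha\ge s_j^{1-\alpha}(\Delta/6)^\alpha\ge\Delta/(12b^{1-\alpha})\ge\Delta/(12e^2)$.
\end{proof}

\subsection{Interpolation and the proof of Proposition~\ref{prop:lower}}
Equip $\R^k$ with the norm $\|w\|=k^{1/2-1/q}\|w\|_q$. This space is isometric to $\ell_q^k$, and
\begin{equation}\label{eq:norms}
\frac{\|w\|_2}{\sqrt k}\le\frac{\|w\|_1}{\sqrt k}\le\|w\|\le\|w\|_2 .
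\end{equation}
Let $S$ be a maximal $s_0^{1/\alpha}$-separated subset of $X$. By~\eqref{eq:count} we have $\log|S|\lesssim k\log k$. For $a\in S$, let $f(a)$ be any vector that $a$ represents. Lemma~\ref{lem:tower} and~\eqref{eq:norms} give $\|f\|_{\Lip(\alpha)}\lesssim1$.

Let $F:X\to\R^k$ extend $f$, and write $K=\|F\|_{\Lip(\alpha)}$. We must show that $K\gtrsim k^{\alpha-1/2}/h$. If $z$ represents $v$, choose $a\in S$ with $d(z,a)^\alpha\le s_0$. Then $\|F(z)-f(a)\|\le Ks_0$, and $\|f(a)-v\|_2\lesssim s_0$ by Lemma~\ref{lem:tower}. So, for a universal constant $C$,
\begin{equation}\label{eq:approx}
z\text{ represents }v\implies\|F(z)-v\|_2\le(K+C)k^{-3/2}.
\end{equation}

For $v\in B_2^k$, let $\mathbf z(v)$ be the random array obtained by rounding the numbers $\langle u_i,v\rangle/s_j$ independently: a number $t$ becomes $\lfloor t\rfloor+1$ with probability $t-\lfloor t\rfloor$, and $\lfloor t\rfloor$ otherwise. Every outcome represents $v$. Define
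$$
\Phi(v)\eqdef\E\big[F(\mathbf z(v))\big].
$$
Finitely many of the hyperplanes $\{v:\langle u_i,v\rangle=ls_j\}$, $l\in\Z$, meet $B_2^k$. The function $\Phi$ is continuous, and it is a polynomial on each cell that these hyperplanes cut out, so it is Lipschitz on $B_2^k$.

Let $v$ lie in the interior of a cell. Let $\mathbf z^{ji+}$ and $\mathbf z^{ji-}$ be the arrays obtained from $\mathbf z(v)$ by forcing the entry $(j,i)$ to be rounded up and down, respectively. Both belong to $X$, and $d(\mathbf z^{ji+},\mathbf z^{ji-})^\alpha=s_jN^{-\alpha}$. Since $\Phi$ is affine in each rounding probability separately, the chain rule gives
$$
\operatorname{div}\Phi(v)=\sum_{j=0}^{h-1}\sum_{i=1}^N\frac1{s_j}\,\E\big\langle F(\mathbf z^{ji+})-F(\mathbf z^{ji-}),u_i\big\rangle .
$$
As $u_i$ is a sign vector, $\langle w,u_i\rangle\le\|w\|_1\le\sqrt k\,\|w\|$ for every $w\in\R^k$. Hence, for almost every $v\in B_2^k$,
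\begin{equation}\label{eq:divupper}
\operatorname{div}\Phi(v)\le hN^{1-\alpha}\sqrt k\,K\lesssim hk^{\frac32-\alpha}K .
\end{equation}

On the other hand, \eqref{eq:approx} implies that $\|\Phi(v)-v\|_2\le(K+C)k^{-3/2}$ on $B_2^k$. Let $\sigma$ be the uniform probability measure on the unit sphere. By the divergence theorem,
\begin{equation}\label{eq:divlower}
\frac1{\mathrm{vol}(B_2^k)}\int_{B_2^k}\operatorname{div}\Phi(v)\,dv=k\int\langle\Phi(v),v\rangle\,d\sigma(v)\ge k\big(1-(K+C)k^{-3/2}\big).
\end{equation}
For $k$ large we have $Ck^{-3/2}\le\frac12$. Comparing~\eqref{eq:divupper} with~\eqref{eq:divlower} then gives
$$
1\lesssim Kk^{-\frac32}+hKk^{\frac12-\alpha}\lesssim hKk^{\frac12-\alpha},
$$
which is the required bound on $K$.\qed

\end{document}
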